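\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\cE}{\mathcal E}
\newcommand{\FB}{\mathscr F}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The size of the touching set in nonlocal obstacle problems\\ and in Signorini's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We bound the dimension of the whole free boundary, degenerate points included, in two unilateral problems for which no frequency function is known.
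For Signorini's problem in isotropic elasticity, with a curved real analytic contact surface, the edge of the contact region has codimension at least two in the body. This is sharp.
For the obstacle problem in $\R^n$ with an analytic obstacle and a dense class of anisotropic stable operators, the free boundary has Minkowski dimension less than $n$, and hence measure zero.
The role of the frequency function in the treatment of touching sheets by Luchese \cite{Luc26} is played here by the positivity of high powers of the Laplacian of the kernel.
\end{abstract}

\paragraph{Introduction.}
How large can the free boundary be in an obstacle problem that has no monotonicity formula?
This note treats two instances of the question.

The first is the problem of Signorini and Fichera \cite{Fic64}, in which an elastic body rests on a frictionless support.
Regularity of the displacement was studied by Kinderlehrer \cite{Kin81} and Schumann \cite{Sch89}.
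Andersson \cite{And16} obtained the optimal regularity and analysed the regular free boundary points.
When the contact surface is flat, R\"uland and Shi \cite{RS22} reduce the isotropic problem to the obstacle problem for the half-Laplacian, to which the scalar theory applies.
For a curved surface there is no such reduction, and to our knowledge the size of the free boundary was not known.

The second is the obstacle problem for a stable operator other than the fractional Laplacian.
Its regular points are well understood \cite{CRS17,AR20,FRS23}.
The remaining, degenerate, points are the subject of an open problem discussed at the end of Chapter~4 of \cite{FR24}.
As far as we know, even for an analytic obstacle they had not been shown to form a null set.

For the fractional Laplacian itself, Focardi and Spadaro \cite{FS18,FS22} proved that the free boundary has locally finite $\mathcal H^{n-1}$ measure when the obstacle is analytic.
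Ferreri, Spolaor and Velichkov \cite{FSV24} obtained the corresponding dimension bound for some nonlinear scalar thin obstacle problems.
These proofs rest on Almgren's frequency function, which is not available in either of our problems.

Touching sets are also studied in Luchese's note \cite{Luc26} on stationary unions of graphs, which builds on Minter and Stanbury \cite{MS26}.
There, single-valued sheets are compared directly along their touching set, which is divided according to the order of contact.
Contact of low order is confined to a small set, a small set is removable, and the fine structure is deduced last, from the analyticity of the sheets.
Our final corollary follows the last two steps, with the solution and the obstacle as the two sheets.
In \cite{Luc26} the order of contact is controlled by a frequency function.
Here it is controlled by Lemma~\ref{lem:positive}, which says that $\Delta^mK>0$ for all large $m$, even if the kernel $K$ is far from radial.
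Because the sheets are ordered, this bounds every high negative moment of the gap between them.

Using the sign of boundary data to exclude infinite-order vanishing is an idea of Baouendi and Rothschild \cite{BR93}, extended to analytic second-order equations by Berhanu \cite{Ber21}.
A related sign argument gives the frequency gaps of Franceschini and Savin \cite{FrS24}.
Our final covering argument is of the kind used for mean porous sets \cite{KR97}.

The result for elasticity is sharp, but the one for anisotropic operators is partial in two respects.
We do not reach the expected dimension $n-1$ on the whole free boundary, and we cover a dense class of analytic kernels rather than all of them.

\paragraph{Statement on the use of AI.}
This note, including its proofs, was produced by an AI system.

\paragraph{Main results.}
Throughout, $n\geq2$ and $0<s<1$.
We write $\dim_MS$ for the upper Minkowski dimension of $S$.

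Let $\mathcal B\subset\R^{n+1}$ be an open set lying on one side of a relatively open, real analytic part $\Sigma$ of its boundary, with outer normal $\nu$.
Let $\sigma(u)=\lambda(\operatorname{div}u)I+\mu(Du+Du^T)$, where $\mu>0$ and $(n+1)\lambda+2\mu>0$.
Signorini's problem with body force $F$ and initial gap $\psi$ is
\begin{equation}\label{eq:signorini}
\begin{aligned}
&-\operatorname{div}\sigma(u)=F&&\text{in }\mathcal B,\\
&\sigma(u)\nu=-p\nu,\quad p\geq0,\quad h:=\psi-u\cdot\nu\geq0,\quad hp=0&&\text{on }\Sigma.
\end{aligned}
\end{equation}
We consider solutions that are $C^{1,\alpha}$ up to $\Sigma$, which is the regularity established in \cite{Sch89}.

\begin{theorem}\label{thm:signorini}
Let $u\in C^{1,\alpha}_{\mathrm{loc}}(\mathcal B\cup\Sigma,\R^{n+1})$ solve \eqref{eq:signorini}, with $F$ real analytic near $\Sigma$ and $\psi$ real analytic on $\Sigma$.
Then $\dim_MS\leq n-1$ for every compact subset $S$ of the relative boundary of $\{h>0\}$ in $\Sigma$.
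\end{theorem}

Hertz contact shows that the bound is attained.

For a function $a$ on $\Sph$, with components $a^\ell$ in the spaces of spherical harmonics of degree $\ell$, set
\[
\|a\|_*:=\sum_{\ell\geq0}5^\ell\sup|a^\ell|.
\]
If $a$ also depends on a parameter, each supremum is taken over the parameter as well.
Every polynomial has finite norm, so such functions are dense in $C^\infty(\Sph)$.

\begin{theorem}\label{thm:stable}
Let $a$ be positive and even with $\|a\|_*<\infty$, and let
\[
\mathcal Lu(x):=\pv\int_{\R^n}\bigl(u(x)-u(x+z)\bigr)\frac{a(z/|z|)}{|z|^{n+2s}}\,dz.
\]
Let $\varphi$ be real analytic in an open set $\Omega\subset\R^n$, and let $u\in L^\infty(\R^n)\cap C(\Omega)$ be a viscosity solution of $\min\{\mathcal Lu,u-\varphi\}=0$ in $\Omega$.
Then $\dim_MS<n$ for every compact $S\subset\Omega\cap\partial\{u>\varphi\}$.
In particular, the free boundary has Lebesgue measure zero.
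\end{theorem}

Analyticity of the obstacle is essential.
If $\mathcal Lu=0$ in $\Omega$ and $f\geq0$ is smooth, then $u$ solves the problem with obstacle $u-f$, and the contact set $\{f=0\}$ is an arbitrary closed set.

We deduce both theorems from one local statement.
Let $B\subset\R^n$ be a ball, let $U\Subset B$ be open, and put
\[
Lv(x):=\pv\int_B\bigl(v(x)-v(y)\bigr)K(x,y)\,dy+b(x)\cdot\nabla v(x)+V(x)v(x),\qquad x\in U.
\]
Here $b$ and $V$ are bounded and continuous, and $b=0$ unless $s>1/2$.
Writing $z=x-y$ and $\hat z=z/|z|$, we call $L$ \emph{admissible} if the following two conditions hold.
\begin{enumerate}[label=\textup{(K\arabic*)}]
\item The kernel has an expansion
\[
K(x,y)=|z|^{-n-2s}\Bigl(a_0(y,\hat z)+\sum_{j\geq1}|z|^{\gamma_j}\bigl(a_j(y,\hat z)+\tilde a_j(y,\hat z)\log|z|\bigr)\Bigr).
\]
The function $a_0$ is positive, continuous and even in $\hat z$. For some $\gamma_*,R\in(0,1]$ we have $\gamma_j\geq2\gamma_*$, $\operatorname{diam}B\leq R/10$ and
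\[
\|a_0\|_*+\sum_{j\geq1}R^{\gamma_j}\bigl(\|a_j\|_*+\|\tilde a_j\|_*\bigr)<\infty.
\]
\item $|K(x,x+z)-K(x,x-z)|\leq C|z|^{-n}$.
\end{enumerate}
We call $L$ \emph{ellipsoidal} if, for each $y$, the function $a_0(y,\hat z)|z|^{-n-2s}$ equals $|Tz|^{-n-2s}$ for some invertible matrix $T$.

\begin{theorem}\label{thm:main}
Let $L$ be admissible, let $\phi$ be real analytic in $U$, and let $h\in C(\overline B)$ be a nonnegative viscosity solution of
\begin{equation}\label{eq:obstacle}
\min\{Lh+\phi,\,h\}=0\qquad\text{in }U.
\end{equation}
Let $S$ be a compact subset of $\FB:=U\cap\partial\{h>0\}$.
Then $\dim_MS<n$.
If $L$ is ellipsoidal, then $\dim_MS\leq n-1$.
\end{theorem}

A homogeneous polynomial of degree $\ell$ that is bounded by one on $\Sph$ is bounded by $(|\re z|+|\im z|)^\ell$ on $\C^n$.
By (K1), therefore, $K(\cdot,y)$ extends holomorphically to the region $|\im z|<|\re z|/10$, where it is bounded by $C|z|^{-n-2s}$, and the series may be differentiated term by term.
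Shrinking $B$ about a point of $U$ only changes $V$ and adds an analytic function to $\phi$.
We may thus assume that $K(x,y)$ is comparable to $|z|^{-n-2s}$ on $B\times B$.

For $x_0\in U$ and small $r$, define
\[
\phi_{x_0,r}(x):=\phi(x)-\int_{B\setminus B_r(x_0)}h(y)K(x,y)\,dy.
\]
This function is holomorphic in the complex ball $\mathbb B_{r/16}(x_0)\subset\C^n$.
In $B_r(x_0)$, the function $h\mathbf 1_{B_r(x_0)}$ solves \eqref{eq:obstacle} with $\phi_{x_0,r}$ in place of $\phi$.
We measure the contact between the two sheets by
\[
\cE(x_0,r):=r^{-2s}\sup_{B_r(x_0)}h+\sup_{\mathbb B_{r/16}(x_0)}|\phi_{x_0,r}|.
\]
For $r'\leq r$ we have
\begin{equation}\label{eq:difference}
\phi_{x_0,r}-\phi_{x_0,r'}=\int_{B_r(x_0)\setminus B_{r'}(x_0)}h(y)K(\cdot,y)\,dy,
\end{equation}
and consequently
\begin{equation}\label{eq:almost-monotone}
\cE(x_0,r')\leq C(r/r')^{2s}\cE(x_0,r).
\end{equation}
We also note that, in the viscosity sense,
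\begin{equation}\label{eq:bounded}
\bigl|L(h\mathbf 1_{B_r(x_0)})\bigr|\leq|\phi_{x_0,r}|\qquad\text{in }B_r(x_0).
\end{equation}
The lower bound is part of \eqref{eq:obstacle}, and so is the upper bound where $h>0$.
At a zero of $h$, a test function touching from above attains its minimum value $0$, so $L$ applied to it is nonpositive.

The proof of Theorem~\ref{thm:main} uses two preliminary results.
The first concerns only the kernel.

\begin{lemma}[Positivity]\label{lem:positive}
There are $m_0\in\mathbb N$ and $c_0,r_0>0$ such that
\[
\Delta_x^mK(x,y)\geq c_0\,(2m)!\,|x-y|^{-n-2s-2m}
\qquad\text{for }m\geq m_0\text{ and }0<|x-y|\leq r_0.
\]
\end{lemma}

\begin{proof}
Put $p_i=n/2+s+i$ and $q_i=1+s+i$.
Then $p_i\geq q_i$ and $4p_iq_i\geq(2i+1)(2i+2)$.
If $Y$ is a spherical harmonic of degree $\ell$ and $\gamma\in\C$, then
\[
\Delta^m\bigl(|z|^{-n-2s+\gamma}Y(\hat z)\bigr)=c_m(\gamma,\ell)\,|z|^{-n-2s+\gamma-2m}Y(\hat z),
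\]
where, with $t=\ell/2$ and $w=\gamma/2$,
\[
c_m(\gamma,\ell)=\prod_{i=0}^{m-1}4\,(p_i+t-w)(q_i-t-w).
\]
Write $c_m:=c_m(0,0)\geq(2m)!$.
We claim that
\begin{equation}\label{eq:multiplier}
|c_m(\gamma,\ell)|\leq C\,5^{\ell+|\gamma|}c_m
\qquad\text{if }\re\gamma\geq0\text{ and }|\im\gamma|\leq1,
\end{equation}
with $C=C(n)$.

Set $\xi_i:=q_i-t-\re w$.
If $\xi_i\geq1$, then
\[
|p_i+t-w|\,|q_i-t-w|\leq(p_i+t)(q_i-t)(1+\xi_i^{-2})\leq p_iq_i(1+\xi_i^{-2}).
\]
These indices therefore contribute at most $\prod_{k\geq1}(1+k^{-2})<4$ to the ratio $|c_m(\gamma,\ell)|/c_m$.
The other indices form an initial segment $0\leq i<k$.
For them, $|q_i-t-w|\leq t+|w|+n$ and $|p_i+t-w|\leq2(t+|w|+n)$.
With $A=\ell+|\gamma|+2n$, they contribute at most $(2A^2)^k/(2k)!\leq e^{\sqrt2A}$.
Since $e^{\sqrt2}<5$, this proves \eqref{eq:multiplier}.

We treat the terms with $j\geq1$ first.
A logarithmic term is the derivative of a power with respect to $\gamma$, and we estimate it by Cauchy's formula on the circle $|\gamma-\gamma_j|=\gamma_*$.
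By \eqref{eq:multiplier} and (K1), the total contribution of these terms to $\Delta_x^mK$ is at most
\[
Cc_m|z|^{-n-2s-2m}|z|^{-\gamma_*}\sum_{j\geq1}(5|z|)^{\gamma_j}\bigl(\|a_j\|_*+\|\tilde a_j\|_*\bigr)
\leq C|z|^{\gamma_*}\,c_m|z|^{-n-2s-2m}.
\]

For the leading term, Euler's product formula gives
\[
\lim_{m\to\infty}\frac{c_m(0,\ell)}{c_m}
=\frac{\Gamma(n/2+s)\,\Gamma(1+s)}{\Gamma(n/2+s+\ell/2)\,\Gamma(1+s-\ell/2)}.
\]
For even $\ell$, this is the eigenvalue on harmonics of degree $\ell$ of the normalised cosine transform
\[
\mathcal Ta(\omega):=\frac{\int_{\Sph}|\omega\cdot\theta|^{2s}a(\theta)\,d\theta}{\int_{\Sph}|\omega\cdot\theta|^{2s}\,d\theta},
\]
by the Funk--Hecke formula (see \cite[Chapter~5]{Rub15}).
Only even $\ell$ occur in $a_0$.
By \eqref{eq:multiplier} and dominated convergence,
\[
\sum_{\ell}\frac{c_m(0,\ell)}{c_m}\,a_0^\ell(y,\omega)\longrightarrow\mathcal Ta_0(y,\omega)\geq\min a_0>0,
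\]
uniformly in $y$ and $\omega$.
The lemma follows on taking $m_0$ large and $r_0$ small.
\end{proof}

The second result plays the role that finiteness of the frequency plays in \cite{Luc26}.

\begin{proposition}[Finite order of contact]\label{prop:order}
For every compact $A\subset U$ there is $r_1>0$ with the following property.
Suppose that $A'\subset A$ is compact and that, for each $x\in A'$, the function $h$ does not vanish identically in $B_{r_1}(x)$.
Then there are $c>0$ and $N<\infty$ such that
\[
\cE(x,r)\geq cr^N\qquad\text{for all }x\in A'\text{ and }0<r\leq c.
\]
\end{proposition}

\begin{proof}
Decrease $r_0$ so that $\cE(x,r_0)$ is defined and bounded for $x\in A$.
Cauchy's estimates give
\[
|\Delta^m\phi_{x,r}(x)|\leq(2m)!\,(C_1/r)^{2m}\cE(x,r),\qquad C_1=16n.
\]
Apply $\Delta^m$ to \eqref{eq:difference} at the centre $x$, with radii $r<r_0$.
Since $h\geq0$, Lemma~\ref{lem:positive} yields, for $m\geq m_0$,
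\begin{equation}\label{eq:moments}
c_0\int_{B_{r_0}(x)\setminus B_r(x)}\frac{h(y)\,dy}{|x-y|^{n+2s+2m}}
\leq\Bigl(\frac{C_1}{r_0}\Bigr)^{2m}\cE(x,r_0)+\Bigl(\frac{C_1}{r}\Bigr)^{2m}\cE(x,r).
\end{equation}
Set $r_1:=r_0/(2C_1)$.
By continuity and compactness there is $\varepsilon>0$ such that $\int_{B_{r_1}(x)\setminus B_\varepsilon(x)}h\geq\varepsilon$ for all $x\in A'$.
For $r\leq\varepsilon$, the left side of \eqref{eq:moments} is then at least $c_0\varepsilon\,4^m(C_1/r_0)^{2m}$.
Fix $m\geq m_0$ with $c_0\varepsilon4^m\geq1+\sup_{x\in A}\cE(x,r_0)$.
We obtain $\cE(x,r)\geq(r/r_0)^{2m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\vartheta:=2^{-10}$.
Given $M>1$, we say that a scale $r$ is \emph{$M$-doubling} at $x$ if $\cE(x,\vartheta r)\geq\cE(x,r)/M$.

\medskip
\noindent\emph{Step 1: Most scales are doubling.}
Proposition~\ref{prop:order} applies with $A'=S$.
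For $x\in S$ and $j\geq j_0$, with $j_0$ large and independent of $x$, put $e_j:=-\log_2\cE(x,2^{-j})$.
Then $-Cj\leq e_j\leq Cj$, and $e_{j+10}-e_j\geq-C$ by \eqref{eq:almost-monotone}.
The sum of the increments $e_{j+10}-e_j$ over $j_0\leq j\leq J$ telescopes, so it is at most $CJ$.
Hence at most $CJ/\log_2M$ of them exceed $\log_2M$.
It follows that for every $\varepsilon>0$ there is $M$ such that, for all $x\in S$ and $J\geq j_0$,
\begin{equation}\label{eq:count}
\#\{j_0\leq j\leq J:\ 2^{-j}\text{ is not $M$-doubling at }x\}\leq\varepsilon J.
\end{equation}

\medskip
\noindent\emph{Step 2: Blow-up at doubling scales.}
Let $x_i\in S$ and $r_i\to0$, with $r_i$ an $M$-doubling scale at $x_i$.
We may assume that $x_i\to x_*$.
Set
\[
h_i(x):=\frac{h(x_i+r_ix)}{r_i^{2s}\cE(x_i,r_i)},
\]
and rescale $L$ and $\phi$ accordingly.
The rescaled operators $L_i$ have kernels uniformly comparable to $|z|^{-n-2s}$.
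By (K2) and the condition on $b$, they are uniformly bounded on each fixed smooth function with bounded derivatives, and this persists under further rescaling.
They converge to the stable operator $L_*$ with kernel $a_0(x_*,\hat z)|z|^{-n-2s}$.
By \eqref{eq:bounded}, we have $0\leq h_i\leq1$ in $B_1$ and $|L_i(h_i\mathbf 1_{B_1})|\leq1$ in $B_{1/16}$.

These facts give a uniform H\"older bound for $h_i$ on $\overline B_{1/32}$, by the argument of Silvestre \cite{Sil06}, which we recall.
Move the zeroth-order term to the right side, and let $\widetilde L$ be any rescaling of the remaining operator.
Suppose that $\widetilde Lv\leq\tau$ in $B_1$, that $v\leq1$ in $B_1$, that $v\leq2|2x|^\alpha-1$ outside $B_1$, and that $v\leq0$ on half of $B_1$.
Take $\zeta\in C_c^\infty(B_{3/4},[0,1])$ with $\zeta=1$ on $B_{1/2}$.
If $v>1-\tau$ somewhere in $B_{1/2}$, then $v+\tau\zeta$ has a maximum over $B_1$ that exceeds $1$, at a point of $B_{3/4}$.
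Testing there gives
\[
\tau\geq c-C\tau-C\int_{|y|>1}\bigl(|2y|^\alpha-1\bigr)|y|^{-n-2s}\,dy,
\]
which is false when $\tau$ and $\alpha$ are small.
Thus $v\leq1-\tau$ in $B_{1/2}$, and iteration gives the H\"older bound.

Let $\rho:=1/32$ and $U_*:=B_{2\vartheta}=B_{\rho/16}$.
Along a subsequence, $h_i\to h_*$ uniformly on $\overline B_\rho$.
By \eqref{eq:almost-monotone} and Montel's theorem, the rescalings of $\phi_{x_i,\rho r_i}$ converge locally uniformly in $\mathbb B_{2\vartheta}$ to a holomorphic function $\phi_*$.
Extend $h_*$ by zero outside $\overline B_\rho$.
Stability of viscosity solutions gives
\[
\min\{L_*h_*+\phi_*,\,h_*\}=0\qquad\text{in }U_*.
\]
This is again a problem of the form \eqref{eq:obstacle}.
We denote its contact function by $\cE_*$.
By \eqref{eq:difference}, the doubling condition passes to the limit, so
\begin{equation}\label{eq:nontrivial}
\cE_*(0,\vartheta)\geq1/M.
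\end{equation}

Let $I$ be the interior of $\{h_*=0\}\cap U_*$.
On $I$ the function $g_*:=L_*h_*+\phi_*$ is analytic and nonnegative.
Define the limiting touching set
\[
Z:=\bigl(U_*\cap\partial\{h_*>0\}\bigr)\cup\{x\in I:g_*(x)=0\},
\]
which is relatively closed in $U_*$.
We claim that $Z$ contains every limit in $U_*$ of free boundary points of the $h_i$.

Such a limit $x$ satisfies $h_*(x)=0$, so we only need to exclude the case $x\in I$, $g_*(x)>0$.
In that case, choose $t$ with $\overline B_t(x)\subset I$ and $g_*\geq2c>0$ on $\overline B_t(x)$.
Then $\varepsilon_i:=\sup_{B_t(x)}h_i\to0$.
In $B_{t/2}(x)$, the function $h_i\mathbf 1_{B_t(x)}$ solves an obstacle problem whose analytic term converges uniformly to $g_*$, and so is at least $c$ for large $i$.
Let $\zeta$ be smooth, with $0\leq\zeta\leq1$, $\zeta=0$ on $B_{t/4}(x)$ and $\zeta=1$ outside $B_{t/2}(x)$.
Suppose that $h_i$ is positive somewhere in $B_{t/4}(x)$.
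Then $h_i\mathbf 1_{B_t(x)}-\varepsilon_i\zeta$ has a positive global maximum $m_i\leq\varepsilon_i$, at a point of $B_{t/2}(x)$ where $h_i>0$.
At this point $L_i(m_i+\varepsilon_i\zeta)+c\leq0$.
This is impossible for large $i$, because the first term is $O(\varepsilon_i)$.
Hence $h_i=0$ in $B_{t/4}(x)$, and the claim follows.

\medskip
\noindent\emph{Step 3: The size of $Z$.}
Let $O$ be the open set of points of $I$ near which $g_*$ vanishes identically.
If $x\in O$, then $\cE_*(x,r)=0$ for small $r$.
Proposition~\ref{prop:order}, applied to the limit problem, shows that $h_*=0$ in $B_{r_1}(x)$, where $r_1$ is locally uniform in $U_*$.
By analyticity, $g_*=0$ in this ball too.
Thus $O$ is relatively closed in $U_*$.
It is not all of $U_*$, by \eqref{eq:nontrivial}, so it is empty.
Consequently $Z$ has empty interior, and $\{x\in I:g_*(x)=0\}$ has Hausdorff dimension at most $n-1$.

Now suppose that $L$ is ellipsoidal.
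After a linear change of variables and a normalisation, $L_*=(-\Delta)^s$.
For these linear equations, viscosity inequalities also hold in the sense of distributions \cite[Chapter~3]{FR24}.
By \eqref{eq:bounded}, $g_*$ is therefore a locally bounded nonnegative function that vanishes on $\{h_*>0\}$.
Let $W(x,t)$ be the extension of $h_*$ given by \cite{CS07}.
It satisfies $\operatorname{div}(t^{1-2s}\nabla W)=0$ for $t>0$, and
\[
-d_s\lim_{t\downarrow0}t^{1-2s}\partial_tW=g_*-\phi_*
\]
for a constant $d_s>0$.
Set
\[
\widetilde W:=\sum_{k\geq0}v_k(x)\,t^{2s+2k},\qquad
v_0:=-\frac{\phi_*}{2sd_s},\qquad
v_k:=-\frac{\Delta v_{k-1}}{2k(2k+2s)}.
\]
Since $\phi_*$ is analytic, the series converges near each point of $U_*\times\{0\}$.
It solves the same equation as $W$, with zero trace and weighted normal derivative $\phi_*$.
Hence $W+\widetilde W$, reflected evenly, solves the lower-dimensional obstacle problem with zero obstacle and has trace $h_*$.
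By \cite[Theorem~1.1]{FS18}, the free boundary of such a solution has locally finite $(n-1)$-dimensional Minkowski content.
We conclude that $\dim_{\mathcal H}Z\leq n-1$ in the ellipsoidal case.

\medskip
\noindent\emph{Step 4: Covering.}
Take $d=n$ in general, and any $d\in(n-1,n)$ if $L$ is ellipsoidal.
Fix $\varepsilon\in(0,1/2)$ and the corresponding $M$ from Step~1.
Fix also an integer $j_1$ with $2^{-j_1}\sqrt n\leq\vartheta$.
Write $l(Q)$ for the side of a cube $Q$.
Given $\eta\in(0,1)$ and $k\in\mathbb N$, call a dyadic cube $Q$ \emph{good} if $\FB\cap Q$ is covered by disjoint dyadic subcubes $Q'$ with
\[
l(Q')\geq2^{-k}l(Q),\qquad\sum l(Q')^d\leq(1-\eta)\,l(Q)^d.
\]

We claim that, for suitable $\eta$ and $k$, every sufficiently small $Q$ is good provided that $2^{j_1}l(Q)$ is $M$-doubling at some point of $S\cap Q$.
Otherwise there are counterexamples $Q_i\ni x_i$ with $\eta=1/(i+1)$, $k=i$ and $l(Q_i)\to0$.
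Apply Step~2 with $r_i=2^{j_1}l(Q_i)$.
Along a subsequence, the rescaled cubes converge to a closed cube $Q_*\subset\overline B_\vartheta$.
By Step~3, the compact set $Z\cap Q_*$ has empty interior, and it is $\mathcal H^d$-null if $d<n$.
In both cases, a relative neighbourhood of it in $Q_*$ is covered by finitely many dyadic subcubes $Q'$ of $Q_*$ with $\sum l(Q')^d<l(Q_*)^d$.
By Step~2, the corresponding subcubes of $Q_i$ cover $\FB\cap Q_i$ for large $i$, which is a contradiction.

Starting from a small dyadic cube $Q_0$, we build a tree of cubes that meet $S$.
The successors of a good cube are taken from its covering, and those of any other cube from its $2^n$ dyadic children.
Let $\alpha(Q)$ and $\beta(Q)$ be the numbers of good and of other ancestors of $Q$, and set
\[
w(Q):=l(Q)^d\,(1-\eta)^{-\alpha(Q)}\,2^{-(n-d)\beta(Q)}.
\]
The successors of $Q$ have total weight at most $w(Q)$.

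Stop each branch at its first cube of side at most $2^{-J}$.
The stopped cubes cover $S\cap Q_0$, have side at least $2^{-J-k}$, and have total weight at most $w(Q_0)$.
Each of them contains a point of $S$.
Applying \eqref{eq:count} and the claim at that point gives $\beta(Q)\leq\varepsilon J$.
Since $k\alpha(Q)+\beta(Q)\geq J-C$, the number of stopped cubes is at most
\[
C\,2^{dJ}\,(1-\eta)^{J/(2k)}\,2^{(n-d)\varepsilon J}.
\]
For $d=n$ this gives $\dim_M(S\cap Q_0)<n$.
In the ellipsoidal case it gives $\dim_M(S\cap Q_0)\leq d+\varepsilon$.
Finitely many cubes $Q_0$ cover $S$, and letting $\varepsilon\downarrow0$ and $d\downarrow n-1$ finishes the proof.
\end{proof}

\paragraph{The two applications.}
It remains to write the two problems in the form \eqref{eq:obstacle}.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $B\Subset\Omega$ be a small ball and let $K(x,y)=a(\hat z)|z|^{-n-2s}$.
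Put $h=u-\varphi$, $b=0$ and $V(x)=\int_{\R^n\setminus B}K(x,y)\,dy$.
Then $L$ is admissible and $\mathcal Lu=Lh+\phi$, where
\[
\phi(x)=\pv\int_B\bigl(\varphi(x)-\varphi(y)\bigr)K(x,y)\,dy+\int_{\R^n\setminus B}\bigl(\varphi(x)-u(y)\bigr)K(x,y)\,dy.
\]
The second integral is analytic near the centre of $B$, by the holomorphic extension of $K$.
In polar coordinates about $x$, the first integral is
\[
\pv\int_{\Sph}a(\theta)\int_0^{\varrho(x,\theta)}\bigl(\varphi(x)-\varphi(x+t\theta)\bigr)t^{-1-2s}\,dt\,d\theta,
\]
where $\varrho(x,\theta)$ is the distance from $x$ to $\partial B$ in the direction $\theta$.
Both $\varphi$ and $\varrho$ are analytic in $x$, and near $t=0$ the linear term cancels because $a$ is even.
So this integral is analytic too, and Theorem~\ref{thm:main} applies.
\end{proof}

The same reduction gives the sharp bound $n-1$ for the tempered kernels $e^{-\lambda|z|}|z|^{-n-2s}$, $\lambda>0$, and for $(-\Delta)^s+b\cdot\nabla$ with $s>1/2$ and $b$ analytic, since these operators are ellipsoidal.

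For elasticity we use the following facts about classical analytic pseudodifferential operators \cite{BK67,BdM69}.
Modulo operators with analytic kernel, they are closed under composition and adjoints, with the usual formulas for the symbols.
They preserve local analyticity, and elliptic ones have parametrices in the same class.
Near the diagonal, the kernel of such an operator of integer order $m$ is an analytic function plus a convergent series.
The $j$th term of the series is the inverse Fourier transform of the $j$th term of the symbol.
It is homogeneous of degree $j-m-n$ in $x-y$, up to a polynomial times a logarithm, and its coefficients are bounded by $C^{j+1}$.
The layer potentials of an elliptic system with constant coefficients on an analytic hypersurface belong to this class.

\begin{proof}[Proof of Theorem~\ref{thm:signorini}]
Take analytic coordinates on $\Sigma$ about a given point, in which the induced metric is Euclidean at the origin.
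Let $|\cdot|_x$ denote the norm of this metric at $x$, on vectors or covectors.
Let $\mathcal A$ be the class of matrix-valued analytic operators for which the $j$th term of the symbol agrees on $\{|\xi|_x=1\}$ with a polynomial in $\xi$ of degree at most $C(j+1)$.
The Fourier transform preserves the degree of spherical harmonics.
It is therefore equivalent to impose this condition on the terms of the kernel, on $\{|z|_x=1\}$.

Differentiating a term $P(x,\xi)|\xi|_x^k$ in $x$ or in $\xi$ raises the degree of the polynomial $P$ by at most two.
Hence $\mathcal A$ is closed under composition and adjoints.
Suppose that $\mathsf P\in\mathcal A$ has symbol $\sum P_j$, and that $\det P_0$ is nonzero and independent of $\xi$ on $\{|\xi|_x=1\}$.
Then $P_0^{-1}$ is polynomial there, by Cramer's rule.
The symbol of the parametrix is given by $Q_0=P_0^{-1}$ and
\[
Q_j=-P_0^{-1}\sum_{\substack{k+l+|\beta|=j\\ l<j}}\frac1{\beta!}\,\partial_\xi^\beta P_k\,D_x^\beta Q_l.
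\]
Each summand has degree at most $\deg Q_l+C(j-l)$, so the parametrix lies in $\mathcal A$.

In the rest of the proof, $\equiv$ means equality up to a function that is analytic near the origin, and boundary data are cut off away from the origin.
After subtracting an analytic particular solution to account for $F$, Somigliana's identity gives
\[
\bigl(\tfrac12+\mathsf D\bigr)u\equiv\mathsf S\bigl(\sigma(u)\nu\bigr).
\]
Here $\mathsf S$ and $\mathsf D$ are the single and double layer potentials of the Kelvin matrix
\[
c_1|X|^{1-n}I+c_2|X|^{-1-n}X\otimes X.
\]
The squared ambient distance between the points of $\Sigma$ with coordinates $x$ and $x+z$ is $|z|_x^2+O(|z|^3)$.
Expanding its powers by the binomial series shows that $\mathsf S,\mathsf D\in\mathcal A$.

The principal symbols are those of the tangent half-space.
In particular, the principal symbol of $\mathsf S$ is positive definite.
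So is that of $\mathsf N:=\mathsf S^{-1}(\frac12+\mathsf D)$, the Dirichlet-to-Neumann map, by Korn's inequality.
By isotropy, their determinants are constant on $\{|\xi|_x=1\}$.
Thus the scalar operator $\mathsf B:=\nu\cdot\mathsf N^{-1}\nu$ lies in $\mathcal A$.
Again by isotropy, its principal symbol is $c|\xi|_x^{-1}$ with $c>0$.
The boundary conditions give $h\equiv\mathsf Bp$.
Therefore
\[
p=Lh+\phi,\qquad L:=\mathsf B^{-1}\in\mathcal A,
\]
with $\phi$ analytic, where $L$ has principal symbol $c^{-1}|\xi|_x$.

Let $-K$ be the kernel of $L$.
The principal symbol is even and the remaining terms have order at most zero.
Hence, on a small ball, $L$ has the form considered in Theorem~\ref{thm:main}, with $s=1/2$ and $b=0$, and (K2) holds.
Since $h\in C^{1,\alpha}$, equation \eqref{eq:obstacle} holds pointwise, and so in the viscosity sense.

To check (K1), we apply the kernel expansion to the adjoint of $L$, and expand the analytic remainder in its Taylor series in $z$.
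This gives
\[
K(x,y)=\sum_{j\geq0}|z|_y^{j-n-1}\Bigl(G_j\bigl(y,z/|z|_y\bigr)+\widetilde G_j\bigl(y,z/|z|_y\bigr)\log|z|_y\Bigr).
\]
Here $G_0$ is positive and depends only on $y$, and $\widetilde G_0=0$.
The functions $G_j$ and $\widetilde G_j$ are polynomials of degree at most $C(j+1)$, with coefficients bounded by $C^{j+1}$.
On the Euclidean unit sphere, $|\theta|_y^2=1+q_y(\theta)$, where the quadratic form $q_y$ is as small as we wish for $y$ near the origin.
Expand the powers and the logarithm of $|\theta|_y$ in powers of $q_y$.
Each resulting angular coefficient $a_j$ or $\tilde a_j$ is a sum over $i\geq0$ of polynomials of degree at most $C(j+1)+2i$, bounded by $C^{j+1}(2\sup|q_y|)^i$.
A polynomial $P$ of degree $k$ satisfies $\|P\|_*\leq C6^k\sup|P|$.
Hence $\|a_j\|_*+\|\tilde a_j\|_*\leq C^{j+1}$ once $\sup|q_y|\leq1/100$, and (K1) holds with $\gamma_j=j$.
Since $L$ is ellipsoidal, Theorem~\ref{thm:main} gives the result.
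\end{proof}

The proof also covers $C^{1,\alpha}$ solutions of the frictionless contact problem for two isotropic bodies along a common analytic interface.
One replaces $\mathsf B$ by the sum of the corresponding operators for the two bodies.

\paragraph{Removability and rectifiability.}
Finally, we feed the bound of Theorem~\ref{thm:stable} back into the equation, as is done with the touching set in \cite{Luc26}.
This yields the sharp dimension on the part of the free boundary where the contact set is thin.

\begin{corollary}
In the setting of Theorem~\ref{thm:stable}, let $\mathcal C^\circ$ be the interior of the contact set $\mathcal C:=\{x\in\Omega:u(x)=\varphi(x)\}$, and let $\Omega':=\Omega\setminus\overline{\mathcal C^\circ}$.
Then $\mathcal Lu=0$ in $\Omega'$, the function $u$ is real analytic there, and $\mathcal C\cap\Omega'$ is contained in countably many analytic hypersurfaces.
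\end{corollary}

\begin{proof}
By \eqref{eq:bounded}, the distribution $\mathcal Lu$ is a locally bounded function in $\Omega$, and it vanishes outside $\mathcal C$.
The set $\mathcal C\cap\Omega'$ lies in the free boundary, so it is null by Theorem~\ref{thm:stable}.
Hence $\mathcal Lu=0$ in $\Omega'$.
The operator $\mathcal L$ is an elliptic analytic pseudodifferential operator, and the values of $u$ outside a ball contribute an analytic function inside it.
Therefore $u$ is analytic in $\Omega'$.

The function $h=u-\varphi$ does not vanish identically on any ball in $\Omega'$, so each of its zeros there has a finite order $m\geq1$.
At such a zero, some derivative $D^\beta h$ with $|\beta|=m-1$ has nonzero gradient.
Its zero set is locally an analytic hypersurface that contains all nearby zeros of $h$ of order $m$.
Taking a countable subcover for each $m$ completes the proof.
\end{proof}

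\end{document}
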